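\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\Lp}{\mathsf{L}}
\newcommand{\Rp}{\mathsf{R}}
\newcommand{\EoL}{\textsc{End-of-Line}}
\newcommand{\mNE}{m_{\mathsf{NE}}}
\newcommand{\mFG}{m_{\mathsf{FG}}}
\newcommand{\nxt}{\mathsf{succ}}
\newcommand{\prv}{\mathsf{pred}}
\newcommand{\test}{\mathsf{test}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\own}{\mathsf{own}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}

\title{Lossless Reductions to Approximate Nash Equilibrium and Free Games}
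\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce \EoL{} instances of size $\Omega(\log^2N/\ep^2)$ to finding an $\ep$-Nash equilibrium of a two-player $N$-action game, for every $\ep$ between $1/\mathrm{polylog}(N)$ and a small constant. This size is within a constant factor of the exponent in the Lipton--Markakis--Mehta algorithm. Earlier reductions lose at least polylogarithmic factors, even when combined with the PCP theorem for PPAD, which we do not use. For all $\ep$ down to order $N^{-1/2}$, we embed weak equilibria of polymatrix games with $\Omega(\log^2(\ep^2N)/\ep^2)$ players, and give an algorithm with the same exponent. The analogous statements hold for free games, with exponent $\log^2(\ep^4N)/\ep^2$. This extends Golowich's lower bound for free games from $\ep\ge2^{-\alpha\sqrt{\log N}}$ to the whole range $\ep=\Omega(N^{-1/4})$.
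\end{abstract}

\paragraph{Statement on AI Use.} This paper, including its proofs, was written by an AI model.

\section{Introduction}

The algorithm of Lipton, Markakis, and Mehta \cite{LMM03} finds an $\ep$-Nash equilibrium of a game with $N$ actions per player in time $2^{O(\log^2N/\ep^2)}$. Lower bounds come from embedding a hard search problem of size $n$ in such a game, and one wants $n$ as close to this exponent as possible. Following work on constant $\ep$ \cite{BPR16,Rub16}, Golowich \cite{Gol26} obtained the quadratic dependence on $1/\ep$. His reduction embeds the weak equilibrium problem for polymatrix games with about
\[
\frac{\log^2N}{\ep^2\,\log^2((\log N)/\ep^2)}
\]
players. Its hardness rested in part on the PCP-for-PPAD conjecture, which OpenAI \cite{Ope26a} has since proved with a further polylogarithmic loss in size.

We remove both losses when $\ep\ge1/\mathrm{polylog}(N)$, and the first loss for all $\ep$. Put
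\[
\mNE:=\frac{\log^2(\ep^2N)}{\ep^2},\qquad \mFG:=\frac{\log^2(\ep^4N)}{\ep^2}.
\]
Both are $\Theta(\log^2N/\ep^2)$ when $\ep\ge N^{-1/5}$. Our source problems may use \emph{$(d,w)$-circuits}, whose gates are arbitrary degree-$d$ polynomial maps on $w$ bits. Size counts only the connections, so Boolean circuits are the case $d=w=2$. Every reduction below is deterministic and takes time $2^{O(\sqrt m)}$, where $m$ is $\mNE$ or $\mFG$ as appropriate.

\begin{theorem}[Nash equilibrium]\label{thm:ne}\leavevmode
\begin{enumerate}
\item[(a)] For every $d\ge2$ there is $\ep_0>0$, and for every $a\ge1$ there are $c,\gamma>0$, with the following property. For large $N$ and $(\log N)^{-a}\le\ep\le\ep_0$, \EoL{} for $(d,n^\gamma)$-circuits of size $n\le c\log^2N/\ep^2$ reduces to $(N,\ep)$-\textsc{Nash}.
\item[(b)] For all $\ep_*,\delta_*>0$ there is $c>0$ such that, whenever $c^{-1}N^{-1/2}\le\ep\le c$, finding an $(\ep_*,\delta_*)$-weak equilibrium of a polymatrix game with at most $c\,\mNE$ players reduces to $(N,\ep)$-\textsc{Nash}.
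\item[(c)] Whenever $\ep^2N\ge2$, $(N,\ep)$-\textsc{Nash} can be solved in time $2^{O(\mNE)}$.
\end{enumerate}
\end{theorem}

For Boolean circuits, part (a) gains a polylogarithmic factor in $n$ over \cite{Gol26,Ope26a}. For wide gates it gains a polynomial factor, since that is the cost in general of simulating them by Boolean gates.

\paragraph{Free games.} Aaronson, Impagliazzo, and Moshkovitz \cite{AIM14} estimate the value of a free game of size $N$ in time $2^{O(\log^2N/\ep^2)}$. Golowich \cite{Gol26} gave a nearly matching lower bound for $\ep\ge2^{-\alpha\sqrt{\log N}}$, with $\alpha$ a small constant.

\begin{theorem}[Free games]\label{thm:fg}\leavevmode
\begin{enumerate}
\item[(a)] With the quantifiers of Theorem~\ref{thm:ne}(a), satisfiability of $(d,n^\gamma)$-circuits of size $n\le c\log^2N/\ep^2$ reduces to $(N,\ep)$-\textsc{FreeGame}.
\item[(b)] For all $\Delta,\delta_*>0$ there is $c>0$ such that, whenever $c^{-1}N^{-1/4}\le\ep\le c$, $(\Delta,\delta_*)$-\textsc{Gap3SAT} with at most $c\,\mFG$ variables reduces to $(N,\ep)$-\textsc{FreeGame}.
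\item[(c)] Whenever $\ep^4N\ge2$, $(N,\ep)$-\textsc{FreeGame} can be solved in time $2^{O(\mFG)}$.
\end{enumerate}
\end{theorem}

The ranges in the two parts (b) are the natural ones. Exact equilibria can be found in time $2^{O(N)}$ and exact values in time $2^{O(\sqrt N)}$, and $\mNE,\mFG$ reach these exponents at the ends of the ranges.

\paragraph{Consequences for running time.} A refutation of the Exponential Time Hypothesis (ETH) has been announced \cite{Ope26b}; see also \cite{MIT26}. We have not checked it and do not use it, but it would also solve Boolean \EoL{} in time $2^{o(n)}$. We therefore state our theorems as unconditional reductions, which pass on whatever hardness the source problems have.

\begin{corollary}\label{cor:time}
Let $\ep=\ep(N)$ be slowly decreasing.
\begin{enumerate}
\item[(i)] Suppose $\ep$ lies in the range of part (a) or (b) of either theorem, and $\tau$ is nondecreasing. An algorithm for the target problem with running time $2^{\tau(m)}$ solves source instances of size $n$ in time $2^{\tau(O(n))+O(\sqrt n)}$.
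\item[(ii)] Suppose that for no $\eta>0$ can \textsc{3SAT} with $n$ clauses be solved in time $2^{O(n^{1-\eta})}$. There is an absolute $c>0$ such that, if $c^{-1}N^{-1/4}\le\ep\le c$, then for no $c'>0$ can $(N,\ep)$-\textsc{FreeGame} be solved in time $N^{((\log N)/\ep^2)^{1-c'}}$.
\end{enumerate}
\end{corollary}

For example, fix $b\ge0$ and suppose that the \EoL{} problem in part (a) has no $2^{o(n/\log^bn)}$-time algorithm. Then, in the range of part (a), approximate Nash has no $2^{o(\mNE/\log^b\mNE)}$-time algorithm, with the same $b$.

We do not prove the parts (a) for $\ep$ below $1/\mathrm{polylog}(N)$. There the route from \EoL{} or \textsc{3SAT} still goes through a PCP theorem and part (b), and inherits the length of the PCP.

\paragraph{Sketch of technical ideas.} A game with $N$ actions can evaluate arbitrary functions of $\Theta(\log N)$ bits. So we never need constraints of constant arity, and it is enough to have a robust fixed-point problem of linear size whose gates have width $n^{\gamma}$. We build one from tensor products of algebraic-geometry codes. We then embed it in a game using Golowich's asymmetric blocks, with new gadgets that waste no logarithmic factor.

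\section{Preliminaries}

Logarithms are base two. As in \cite{Gol26}, a function $\ep(N)$ is \emph{slowly decreasing} if it is efficiently computable and nonincreasing, and $\ep(N+1)=\Omega(\ep(N))$.

\subsection{Normal-form games and free games}

In $(N,\ep)$-\textsc{Nash}, players $\Lp$ and $\Rp$ have at most $N$ actions each and payoffs in $[0,1]$. The task is to find mixed strategies from which neither can gain more than $\ep$ by deviating.

A \emph{free game} has question sets $X,Y$, answer sets $A,B$, and a verifier $V:X\times Y\times A\times B\to[0,1]$. Its value is the maximum of $\E\,V(x,y,f(x),g(y))$ over $f:X\to A$ and $g:Y\to B$, with $x,y$ uniform and independent. In $(N,\ep)$-\textsc{FreeGame} we have $|X||Y||A||B|\le N$ and must estimate the value to within $\ep$. Our reductions to this problem make polynomially many nonadaptive queries. All input numbers have $\mathrm{poly}(N)$ bits.

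\subsection{Source problems}

A \emph{$(d,w)$-circuit} is an acyclic circuit with unrestricted fan-out in which each gate has at most $w$ inputs and $w$ outputs. Each output of a gate is an explicitly given polynomial over $\F_2$, of degree at most $d$, in the inputs of that gate. The \emph{size} is the total number of inputs and outputs of the circuit and of all its gates. The \emph{wires} are the circuit inputs and the gate outputs.

An \EoL{} instance is a circuit computing two maps $S,P$ from bit strings to bit strings of the same length, with $P(0)=0\ne S(0)$. A solution is a string $u$ with $P(S(u))\ne u$, or with $u\neq0$ and $S(P(u))\ne u$.

Our polymatrix games have two actions per player, degree at most three, and edge payoffs in $[0,1]$. In an \emph{$(\ep_*,\delta_*)$-weak equilibrium}, all but a $\delta_*$ fraction of the players have regret at most $\ep_*$.

In $(\Delta,\delta_*)$-\textsc{Gap3SAT}, each variable occurs in between one and $\Delta$ clauses. We must distinguish satisfiable formulas from those in which every assignment violates a $\delta_*$ fraction of the clauses. For suitable absolute $\Delta,\delta_*$, \textsc{3SAT} with $n$ clauses reduces in polynomial time to this problem with $n\,\mathrm{polylog}(n)$ variables \cite{Din07}.

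\subsection{Wide systems}

A \emph{system} of size $M$, width $w$ and degree $\Delta$ has a set of gates $g$, each with a \emph{scope} $I_g\subseteq[M]$ of at most $w$ coordinates. Each coordinate lies in between one and $\Delta$ scopes.

In a \emph{fixed-point system}, sets $O_g\subseteq I_g$ partition $[M]$, and gate $g$ has a function $f_g:[-1,1]^{I_g}\to[-1,1]^{O_g}$, which need not be continuous. A \emph{$\delta$-solution} is a point $x\in[-1,1]^M$ for which there are finitely supported random \emph{views} $a^g\in[-1,1]^{I_g}$ with
\[
\sum_g\Big(\E\|a^g-x_{I_g}\|_1+\|\E f_g(a^g)-x_{O_g}\|_1\Big)\le\delta M .
\]

In a \emph{constraint system}, gate $g$ has a set $A_g\subseteq\{\pm1\}^{I_g}$. The system is \emph{satisfiable} if some $x$ has $x_{I_g}\in A_g$ for all $g$. It is \emph{$\delta$-inconsistent} if, for every choice of $a^g\in A_g$, at least $\delta M$ coordinates are \emph{disputed}, that is, given different values by two gates.

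We require that membership in $A_g$, and the values of $f_g$ on any fixed grid to any fixed accuracy, can be computed in time $2^{O(w)}\mathrm{poly}(M)$.

\subsection{Codes}

\begin{fact}[\cite{GS96,SAKSD01}]\label{fact:ag}
For every $d$ there is a finite field $\F$ of characteristic two such that, for each $k$, one can construct in polynomial time linear codes $C\subseteq C'\subseteq\F^\ell$, with $\ell=O(k)$, as follows. The code $C$ has dimension $k$ and is systematic on the first $k$ coordinates. The code $C'$ has relative distance at least $1/2$ and contains every coordinatewise product of at most $d+1$ words of $C$.
\end{fact}

To see this form of the statement, take a power of two $q\ge4d+5$ and the least $j$ with $q^j\ge k$. Level $j$ of the Garcia--Stichtenoth tower over $\F_{q^2}$ has genus at most $q^j$, and $(q-1)q^j$ evaluation points. Let $C$ be a subcode of the one-point code of degree $2q^j$, and let $C'$ be the one-point code of degree $2(d+1)q^j$.

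\begin{fact}[Viderman \cite{Vid15}]\label{fact:test}
Fix $D\ge3$, and let $C$ be a linear code of relative distance at least $1/2$. The relative distance of any array from $C^{\otimes D}$ is at most a constant, depending on $D$, times the average relative distance of its axis-parallel two-dimensional planes from $C\otimes C$.
\end{fact}

Viderman's main theorem is the corresponding statement for hyperplanes; applying it $D-2$ times gives this one.

\section{Technical Overview}

\paragraph{From systems to games.} Player $\Lp$ stores the point $x$, split into $\Theta(t)$ blocks and compressed as in \cite{Gol26}. Player $\Rp$ chooses a gate of width $O(t)$ and guesses its inputs. This takes $M2^{O(t)}$ actions and makes the relevant payoffs of order $t/\sqrt M$. Solving for $t$ gives the exponent $\mNE$. In \cite{Gol26}, keeping $x$ inside the cube costs a factor $\log M$ in the number of bits of an action. Here each gate instead fines $\Lp$ for those of its own coordinates that are out of range.

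\paragraph{Computing on encoded data.} We encode $O(n)$ bits by a tensor code of constant dimension $D$. A gate sees a whole line or plane. It can therefore decode, apply a low-degree map, and encode again. Any wiring pattern can be realized by $O(D)$ rounds of operations on lines. Thus a constant number of rounds, on arrays of size $O(n)$, suffice to test an encoded state, correct it, and compute its neighbors on a path.

\paragraph{Following the path.} We draw the paths in the cube and define a map which depends on the distance to the drawing. Very near a path it moves points forward along the path. Somewhat farther away it moves them backward, and farther still it sends them to the known source. The moves have constant length and follow the path around its corners, so no smoothing is needed.

\section{Technical lemmas}

The three lemmas of this section are proved in Appendix~\ref{app:proofs}. The first sharpens the hypercube lemma of \cite{Gol26}, whose set has size $h^42^t$.

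\begin{lemma}[A small polytope containing a scaled cube]\label{lem:cube}
Let $b$ be a power of $16$, let $h=tb$, and let $\rho=1/(81\sqrt b)$. There is a set $\cV=-\cV\subseteq\{\pm1\}^h$ of size $O(b2^t)$ with $\rho[-1,1]^h\subseteq\operatorname{conv}\cV$. It can be listed in time $2^{O(t+\sqrt b)}$.
\end{lemma}

\begin{lemma}[Layout]\label{lem:layout}
Take a system of constant degree $\Delta$ and an integer $t$ with $w\le t\le\sqrt M$. Its gates can be merged into $h=tb$ gates of width at most $2t$, some possibly empty, where $b=\Theta(M/t^2)$ is a power of $16$. With $T=2\Delta t$, there is an injection $i\mapsto(\col(i),\own(i))\in[T]\times[h]$ such that the coordinates in each merged scope have distinct colors $\col(i)$. Moreover $Th=\Theta(M)$.
\end{lemma}

A merged gate applies all the functions, or imposes all the constraints, of its members. Merging preserves satisfiability and $\delta$-inconsistency. A $\delta$-solution of the merged system is a $\Delta\delta$-solution of the original one.

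\paragraph{Programs.} Fix constants $d$ and $D\ge5$, let $k=\lceil(C_0n)^{1/D}\rceil$ for a large constant $C_0$, and take the codes of Fact~\ref{fact:ag}. A \emph{message} is an element $z\in\F^{[k]^D}$. Its encoding $E(z)$ is the word of $C^{\otimes D}$ extending $z$, with each field element written as $\log|\F|$ signs.

An \emph{array} assigns $O(1)$ numbers in $[-1,1]$ to each point of $[\ell]^D$. We write $\|\cdot\|$ for the average absolute value of the entries, and measure distances between arrays in this norm. Distinct encodings are at distance at least some constant $\kappa\in(0,1)$. Let $\test(X)$ be the average distance of the axis-parallel planes of $X$ from $C\otimes C$.

A \emph{step} fixes a class of parallel axis-parallel planes. Each plane has a gate, which reads the existing arrays on that plane and writes one array on that plane. A \emph{program} consists of $O(1)$ steps. Its arrays have $\Theta(n)$ entries in total, and its gates have width $O(n^{2/D})$.

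A \emph{$\delta$-run} gives values to all the arrays so that the following holds in every step. The gates have random views of their inputs, whose expected distance from the true inputs is at most $\delta$ on average over the gates. The array written is within $\delta$ of the expected output on these views.

A \emph{projection} is a map on messages in which each output symbol is a copy of a chosen input symbol or is zero. A \emph{block map} applies to each line in the first direction a polynomial map $\F^k\to\F^k$ of degree at most $d$, which may depend on the line. A map is \emph{shallow} if it is a composition of $O(1)$ projections and block maps.

\begin{lemma}[Robust computation]\label{lem:robust}
We have $\test(X)\le\min_z\|X-E(z)\|\le O(\test(X))$. There are also a constant $\eta_0>0$ and programs with the following guarantees in every $\delta$-run.
\begin{enumerate}
\item[(i)] \emph{Broadcast.} The output is within $O(\delta)$ of the constant array whose value is the mean, over the grid, of a given $O(1)$-Lipschitz function of the entries at a point. The same can be done for $\test(X)$. (Such values are rescaled to lie in $[-1,1]$.)
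\item[(ii)] \emph{Correction.} If the input is within $\eta_0$ of $E(z)$, the output is within $O(\delta)$ of $E(z)$.
\item[(iii)] \emph{Evaluation.} Given a shallow map $\phi$, if the input is within $\zeta$ of $E(z)$, the output is within $O(\zeta+\delta)$ of $E(\phi(z))$. The gates of this program always output signs.
\end{enumerate}
\end{lemma}

We produce shallow maps in the following way. Take a map on $O(n)$ bits, together with a family of gates of degree $d$, width at most $k$ and total size $O(n)$ applied to its input bits. Call the map \emph{local} if each of its $O(n)$ output bits depends on $O(1)$ input bits and gate outputs.

On Boolean inputs padded with zeros, a local map agrees with a shallow one. Indeed, a projection packs the inputs of the gates into lines and keeps a copy of the input bits, and a block map evaluates the gates. A second projection gathers the $O(1)$ arguments of each output bit, and a second block map evaluates these functions as multilinear polynomials. A last projection puts the results in place. For the second block map we enlarge $d$ to a suitable absolute constant.

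\section{A lossless reduction to approximate Nash equilibrium}

\subsection{From fixed-point systems to games}

\begin{proposition}\label{prop:game}
For all $\Delta,\delta>0$ there is $c>0$ such that the following holds. Let $\ep\le c$ and $L=\log(\ep^2N)$. Finding a $\delta$-solution of a fixed-point system of degree $\Delta$, size $M\le cL^2/\ep^2$ and width $w\le\min\{cL,\sqrt M\}$ reduces to $(N,\ep)$-\textsc{Nash}.
\end{proposition}

\begin{proof}
Apply Lemmas~\ref{lem:layout} and~\ref{lem:cube} with a value of $t$ chosen at the end. Let $K$ be a large integer constant, and let $Q$ be the set of multiples of $1/K$ in $[-1,1]$. We round the values of $f_g$ to accuracy $1/K$, which affects the final error by $O(1/K)$.

\paragraph{Construction of the actions.} An action of $\Lp$ is a pair $(s,v)\in\{0,\dots,T\}\times\cV$. A mixed strategy of $\Lp$ defines
\[
x_i=\frac{2T}\rho\,\E\big[\mathbf 1_{s=\col(i)}\,v_{\own(i)}\big]\quad(i\in[M]),\qquad
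y_g=\frac2\rho\,\E\big[\mathbf 1_{s=0}\,v_g\big]\quad(g\in[h]).
\]
By Lemma~\ref{lem:cube}, $\Lp$ can realize every $(x,y)\in[-1,1]^M\times[-1,1]^h$, and perhaps other points. If it can realize $(x,y)$, it can also realize $(0,y)$, by giving $v$ a random sign when $s\ne0$. An action of $\Rp$ is a triple $(g,a,\beta)$ with $a\in Q^{I_g}$ and $\beta\in\{-1,0,1\}^{I_g}$.

\paragraph{Payoffs.} Define
\begin{align*}
\cA&=\frac1T\sum_{i\in I_g}(2a_ix_i-a_i^2),&
\cB&=\frac1T\sum_{i\in O_g}(f_g(a)_i-a_i)\,x_i,\\
\cP&=\frac KT\sum_{i\in I_g}(\beta_ix_i-|\beta_i|),&
\cY&=K\Big(y_g-\frac1h\sum_{g'}y_{g'}\Big).
\end{align*}
Player $\Rp$ receives $\rho(\cA+\cP-\cY)$ and player $\Lp$ receives $\rho(\cB-\cP+\cY)$. These are affine in $(x,y)$, so they define a bimatrix game. A pure action of $\Lp$ makes at most one $x_i$ with $i\in I_g$ nonzero, so all payoffs are $O(K)$. After rescaling them to $[0,1]$, an $\ep$-Nash equilibrium has regret at most $\rho/K$ in the original units, provided that $\ep\le c_1t/\sqrt M$ for a small constant $c_1=c_1(K,\Delta)$.

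\paragraph{Enforcing the constraints.} Fix such an equilibrium, and now let $\cA,\cB,\cP,\cY$ denote expectations. We write $\cB(x')$ for the value of $\cB$ when $x$ is replaced by $x'$. Until the last paragraph of the proof, implied constants do not depend on $K$.

Let $p$ be the distribution of $g$, and let $\theta$ be its $\ell_1$ distance from uniform. Let $a^g$ have the conditional distribution of $a$ given $g$, chosen arbitrarily if $p_g=0$. Let $\bar x$ be $x$ clipped to $[-1,1]^M$, and put
\[
e_g=\frac1T\sum_{i\in I_g}|x_i-\bar x_i|,\qquad e=\sum_gp_ge_g,\qquad e'=\frac1h\sum_ge_g .
\]
Recall that $|I_g|\le T$. On gate $g$, the terms $\cA$ and $\cB$ at $\bar x$ are at most $3$ and $2$ in absolute value, and each differs from its value at $x$ by at most $2e_g$. The best $\beta$ earns $Ke_g$.

Player $\Rp$ may switch to the best $\beta$, so $\cP\ge Ke-1/K$. Player $\Lp$ may switch to $(0,y)$, so $\cB-\cP\ge-1/K$. Hence $Ke\le2+2e+2/K$, and $e=O(1/K)$.

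Next, $\Rp$ may choose $g$ uniformly and play $a^g$ with the best $\beta$. This makes the term $\cY$ vanish, so
\[
\cY-\cP\le3\theta+2e+2e'-Ke'+1/K\le3\theta+O(1/K).
\]
Player $\Lp$ may switch to any $x'\in[-1,1]^M$ together with $y'_g=\operatorname{sign}(p_g-1/h)$. The term $\cP$ is then nonpositive and the term $\cY$ equals $K\theta$. Thus $\cB-\cP+\cY\ge\cB(x')+K\theta-1/K$. Combining the last two bounds gives
\begin{equation}\label{eq:vi}
\cB(x')-\cB(\bar x)+(K-3)\theta\le O(1/K)\qquad\text{for all }x'\in[-1,1]^M.
\end{equation}
Taking $x'=\bar x$ shows that $\theta=O(1/K)$.

\paragraph{Decoding.} Player $\Rp$ may replace $a$ by the grid point nearest to $\bar x_{I_g}$. Since $2a_i\bar x_i-a_i^2=\bar x_i^2-(a_i-\bar x_i)^2$, this gives
\[
\sum_g\frac{p_g}T\,\E\|a^g-\bar x_{I_g}\|_2^2\le K^{-2}+4e+1/K=O(1/K).
\]
Replacing $p$ by the uniform distribution costs $O(\theta)$. As $Th=\Theta(M)$, Cauchy--Schwarz gives $\sum_g\E\|a^g-\bar x_{I_g}\|_1=O(M/\sqrt K)$.

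For $i\in O_g$ put $\varphi_i=\E f_g(a^g)_i$ and $\alpha_i=\E a^g_i$. Use $x'=\varphi$ in \eqref{eq:vi}, and again replace $p$ by the uniform distribution. We get $\langle\varphi-\alpha,\varphi-\bar x\rangle\le O(M/K)$, and so
\[
\|\varphi-\bar x\|_2^2\le O(M/K)+2\|\alpha-\bar x\|_1=O(M/\sqrt K).
\]
Therefore $\bar x$ is an $O(K^{-1/4})$-solution. Fix $K$ so that it is a $\delta$-solution of the original system.

\paragraph{Parameter calibration.} Each player has at most $M2^{C_1t}$ actions, for a constant $C_1$. Take $t=\max\{w,\lceil\ep\sqrt M/c_1\rceil\}$. If $c$ is small, then $t\le\sqrt M$ and $C_1t\le L/2+C_1$. The number of actions is then at most $cL^2\ep^{-2}2^{L/2+C_1}\le2^L\ep^{-2}=N$. Since $b=O(\ep^{-2})$, the reduction takes time $\mathrm{poly}(N)\,2^{O(1/\ep)}=2^{O(\sqrt{\mNE})}$.
\end{proof}

\subsection{A shallow successor map}

Fix an \EoL{} instance given by a $(d,n^{1/D})$-circuit of size $n$. Add $O(n)$ Boolean gates so that one wire indicates whether the input is $0$. Let $W(u)\in\{0,1\}^{n'}$ list the wire values on input $u$ in topological order; we may assume $n'\ge3$. Let $W_i(u)$ be this list with all but the first $i$ entries blank. The set $V$ of \emph{valid states} consists of the triples
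\[
[+,u,i]=(+,W(u),W_i(S(u))),\qquad[-,u,i]=(-,W(u),W_i(P(u)))\qquad(0\le i\le n').
\]
We call $u$ the \emph{label} of the state. The map $\nxt$ moves along the sequence
\[
[-,u,n']\to\dots\to[-,u,0]\to[+,u,0]\to\dots\to[+,u,n']\to(-,W(S(u)),W(u)).
\]
The last triple is valid exactly when $P(S(u))=u$, and then it equals $[-,S(u),n']$. The map $\prv$ moves in the other direction, and sends $[-,u,n']$ to $(+,W(P(u)),W(u))$. There is one exception: it fixes the state $z_0=[-,0,n']$.

Join $z\in V$ to $\nxt(z)$ whenever the latter is valid. No edge enters $z_0$, since $P(0)=0\ne S(0)$, and $\prv$ reverses every edge. So the graph is a disjoint union of directed paths and cycles, each with at least $2n'+2$ vertices. If the label of $z$ is not a solution, one can walk two steps from $z$ in either direction, except that a backward walk stops at $z_0$.

Both maps are local. For a state $(\pm,A,B)$, their output in position $j$ is determined by:
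\begin{itemize}
\item the sign, the entries $A_j,B_{j-1},B_j,B_{j+1},B_1,B_{n'}$, and the zero indicator in $A$;
\item the value that wire $j$ ought to have in $B$. This is the output of its gate applied to $B$, with blanks read as $0$, or, for an input wire, the appropriate output of $S$ or $P$ in $A$.
\end{itemize}
Validity is a list of local conditions too: $A$ obeys all gates, the blanks in $B$ form a suffix, and each nonblank $B_j$ has the value it ought to have.

Write states in binary and pad them with zeros to form messages. Then $\nxt$ and $\prv$ are shallow. There is also a pair $\nu$ of shallow maps with $V=\{z:\nu(z)=0\}$. Its first member lists $z_j^2-z_j$ on the positions of the state and $z_j$ on the padding. Its second member lists the violated local conditions.

\subsection{Following the path}

\begin{proposition}\label{prop:path}
Fix $d$ and $D\ge5$. There is $\delta>0$ such that \EoL{} for $(d,n^{1/D})$-circuits of size $n$ reduces to finding a $\delta$-solution of a fixed-point system of size $\Theta(n)$, width $O(n^{2/D})$ and constant degree.
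\end{proposition}

The system has two distinguished arrays, the \emph{registers} $x=(X_1,X_2)$. We put $\|x\|=\|X_1\|+\|X_2\|$. Draw each edge $z\to z'$ as two straight segments,
\[
(E(z),E(z))\longrightarrow(E(z),E(z'))\longrightarrow(E(z'),E(z')).
\]
Let $\Gamma$ be the resulting metric graph, in which each segment has length one, and let $o=(E(z_0),E(z_0))$. On each segment one register is constant. Since $E(z)$ is a vertex of the cube, for arrays $Y,Y'$ and $\tau\in[0,1]$ we have
\begin{equation}\label{eq:extreme}
\|(1-\tau)Y+\tau Y'-E(z)\|=(1-\tau)\|Y-E(z)\|+\tau\|Y'-E(z)\|.
\end{equation}

\begin{lemma}\label{lem:sep}
For $p,p'\in\Gamma$ we have $\|p-p'\|\ge\kappa\min\{\mathrm{dist}_\Gamma(p,p'),1\}$.
\end{lemma}

\begin{proof}
Suppose the segments of $p$ and $p'$ keep the same register constant. Either their constants differ or they are the same segment, and the bound is clear in both cases.

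Otherwise, let $p$ be at parameter $\tau$ on the first segment of an edge $y\to y'$, and $p'$ at parameter $\tau'$ on the second segment of an edge $z\to z'$. Apply \eqref{eq:extreme} to both registers. If $y=z$, then $\|p-p'\|\ge\kappa(\tau'+1-\tau)$. If $y=z'$, then $\|p-p'\|\ge\kappa(1-\tau'+\tau)$. In each case the bracket is the length of an arc from one point to the other. If $y\notin\{z,z'\}$, the first register alone contributes at least $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
Put $K=6/\kappa$. Choose a small constant $\eta$, and then a much smaller constant $\delta$. Constants in $O(\delta)$ may depend on $\eta$.

\paragraph{The system.} For $i=1,2$, apply the correction program to $X_i$. From its output, compute arrays $U_i$ and $Z_{i,j}$, $|j|\le2$, with the evaluation programs for $\nu$ and $\nxt^j$. Negative powers of $\nxt$ mean powers of $\prv$. Let $\gamma_i$ be the piecewise linear curve on $[-4,4]$ with
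\[
\gamma_i(2j)=(Z_{i,j},Z_{i,j}),\qquad\gamma_i(2j+1)=(Z_{i,j},Z_{i,j+1}).
\]
Let $\Theta$ be the set of multiples of $1/\lceil16/\eta\rceil$ in $[-2,2]$. Define
\begin{align*}
R_i&=\test(X_i)+\|U_i-E(0)\|+\min_{\theta\in\Theta,\,|\theta|\le1}\|x-\gamma_i(\theta)\|,\\
\theta_i&=\max_{\theta\in\Theta}\big(\theta-K\|x-\gamma_i(\theta)\|\big),\quad\text{clipped to }[-2,2].
\end{align*}
The second term of $R_i$ is summed over the two members of $\nu$. Now set
\[
r=\frac{\min\{R_1,R_2\}}\eta,\quad s=\max\{2-8r,-2\},\quad\lambda=\min\{(2r-1)_+,1\},\quad w_i=(2\eta-R_i)_+,
\]
\[
F=\lambda o+(1-\lambda)\,\frac{w_1\gamma_1(\theta_1+s)+w_2\gamma_2(\theta_2+s)}{\max\{w_1+w_2,\eta\}}.
\]
Each entry of $F$ is an $O(1)$-Lipschitz function of the array entries at that point and of $O(1)$ numbers that Lemma~\ref{lem:robust}(i) can broadcast. Broadcast them, and let a last step write $F$ into the registers.

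All the gates together form a fixed-point system with the stated parameters. A $\delta$-solution is an $O(\delta)$-run of every step, so
\[
x=F+O(\delta),
\]
where $F$ is given by the exact formulas above, applied to the actual arrays.

We claim that some register is within $\eta_0$ of $E(z)$, for a state $z\in V$ whose label is a solution. Running the correction program without noise then recovers $z$. Suppose the claim is false.

For $z\in V$ whose label is not a solution, let $\gamma_z$ be the curve defined as above from the exact arrays $E(\nxt^jz)$. It traces an arc of $\Gamma$ isometrically, except that on reaching $o$ in the backward direction it stays there.

\paragraph{Step 1: if $x$ is within $O(\delta)$ of $\Gamma$, then $r\le1/8$.} Let $p\in\Gamma$ be the nearby point, and suppose that register $i$ is constantly $E(z)$ on its segment. The label of $z$ is not a solution, and $p\in\gamma_z([-1,1])$. By Lemma~\ref{lem:robust}, the first two terms of $R_i$ are $O(\delta)$ and $\gamma_i=\gamma_z+O(\delta)$. The curve has speed at most $2$ in the norm, so $R_i\le\eta/16+O(\delta)\le\eta/8$.

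If $r\ge1$, then $F=o$, contradicting Step 1. So $r<1$, and $w_1+w_2>\eta$.

\paragraph{Step 2: the two registers propose the same point.} Suppose $w_i>0$. Then $\test(X_i)<2\eta$, so $X_i$ is within $\eta_0$ of some $E(z_i)$. Hence $U_i=E(\nu(z_i))+O(\delta)$, and $\|U_i-E(0)\|<2\eta$ forces $z_i\in V$. Its label is not a solution, and $\gamma_i=\gamma_{z_i}+O(\delta)$. So there is $\theta_i^*\in\Theta\cap[-1,1]$ with
\[
\|x-\gamma_{z_i}(\theta_i^*)\|\le3\eta .
\]
If $z_i=z_0$, we take $\theta^*_i\ge0$.

Let $\hat\theta_i$ be the maximum over $\Theta$ of $\psi(\theta)=\theta-K\|x-\gamma_{z_i}(\theta)\|$. If $z_i=z_0$, negative values of $\theta$ do worse than $0$ and can be ignored. For the remaining $\theta$, Lemma~\ref{lem:sep} gives $\|\gamma_{z_i}(\theta)-\gamma_{z_i}(\theta_i^*)\|\ge\kappa|\theta-\theta_i^*|/3$. Hence
\[
\psi(\theta)\le\theta_i^*-|\theta-\theta_i^*|+3K\eta,\qquad\psi(\theta_i^*)\ge\theta_i^*-3K\eta .
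\]
Thus $|\hat\theta_i-\theta_i^*|\le3K\eta\le0.01$, every maximizer is within $6K\eta$ of $\theta^*_i$, and $\theta_i=\hat\theta_i+O(\delta)$.

If both weights are positive, the two points $\gamma_{z_i}(\theta_i^*)$ are within $K\eta$ of each other along $\Gamma$. So $z_1$ and $z_2$ are equal or adjacent. For some $j\in\{-1,0,1\}$ we then have $\gamma_{z_2}(\theta)=\gamma_{z_1}(\theta+2j)$ on the common domain, and $|\theta_1^*-\theta_2^*-2j|\le K\eta$. After this shift, the maximizers of either problem lie in the range of the other. Therefore $\hat\theta_1=\hat\theta_2+2j$, and $\gamma_{z_1}(\hat\theta_1+s)=\gamma_{z_2}(\hat\theta_2+s)$.

Choose any $i$ with $w_i>0$, and put $p=\gamma_{z_i}(\theta^*_i)$ and $p'=\gamma_{z_i}(\hat\theta_i+s)$. We have shown that
\begin{equation}\label{eq:fixed}
\|x-p\|\le3\eta,\qquad x=\lambda o+(1-\lambda)p'+O(\delta).
\end{equation}

\paragraph{Step 3: the contradiction.} Suppose $\lambda=0$. Then $x$ is within $O(\delta)$ of $p'\in\Gamma$, so Step 1 gives $s\ge1$. Thus $p'$ is at least $0.99$ ahead of $p$ along $\Gamma$. By Lemma~\ref{lem:sep}, $\|p-p'\|\ge0.99\kappa$, which contradicts \eqref{eq:fixed}.

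Suppose $\lambda>0$. Then $r>1/2$ and $s=-2$. If $p'=o$, then $x=o+O(\delta)$, contradicting Step 1. So $p'$ is at least $1.99$ behind $p$ along $\Gamma$. In particular $p$ is not on the segment leaving $o$, and hence some register of $p$ equals $E(z)$ with $z\ne z_0$. Applying \eqref{eq:extreme} and \eqref{eq:fixed} to that register gives $\lambda\kappa\le4\eta$. Then
\[
\|p-p'\|\le4\eta+\lambda\|o-p'\|\le4\eta+16\eta/\kappa<\kappa,
\]
which contradicts Lemma~\ref{lem:sep}.
\end{proof}

\subsection{Completing the proof of the reduction}

\begin{proof}[Proof of Theorem~\ref{thm:ne}(a) and (b)]
Instances of bounded size are solved directly.

For (a), take $D=\lceil4a\rceil+5$ and $\gamma=1/D$. Since $n\le(\log N)^{2+2a}$, the system of Proposition~\ref{prop:path} has width $O(n^{2/D})=o(\log N)$, and this width is also at most $\sqrt M$. Moreover $L=(1-o(1))\log N$. So Proposition~\ref{prop:game} applies when $c$ is small and $\ep$ is below a constant depending on $a$ and $d$. To make $\ep_0$ independent of $a$, use the construction for $a=1$ whenever $\ep\ge1/\log N$. Smaller $\ep$ are below the required constant once $N$ is large.

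For (b), name the actions $\pm1$ and let $x_i$ be the expected action of player $i$. Let $d_i(x)\in[-3,3]$ be the advantage of action $1$ over action $-1$. It is affine in at most three coordinates, with coefficients at most $1$ in absolute value. Gate $i$ reads player $i$ and its neighbors, and outputs $\operatorname{sign}d_i(a)$. This system has width and degree at most $4$.

The regret of player $i$ is $(|d_i(x)|-x_id_i(x))/2$, and
\[
|d_i(x)|-\operatorname{sign}(d_i(a))\,d_i(x)\le2|d_i(a)-d_i(x)| .
\]
So a $\delta$-solution has average regret $O(\delta)$. For small $\delta$ it is an $(\ep_*,\delta_*)$-weak equilibrium, by Markov's inequality. Now apply Proposition~\ref{prop:game}. The lower bound on $\ep$ makes $L$ large enough for width $4$.
\end{proof}

\section{A lossless reduction to free games}

\subsection{The free-game instance}

\begin{proposition}\label{prop:free}
For all $\Delta\ge2$ and $\delta>0$ there is $c>0$ such that the following holds. Let $\ep\le c$ and $L=\log(\ep^4N)$. For constraint systems of degree $\Delta$, size $M\le cL^2/\ep^2$ and width $w\le\min\{cL,\sqrt M\}$, distinguishing satisfiable from $\delta$-inconsistent systems reduces to $(N,\ep)$-\textsc{FreeGame}.
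\end{proposition}

Apply Lemma~\ref{lem:layout}. If a merged gate has no allowed assignment, the system is unsatisfiable and we stop. Identify $[h]$ with $[t]\times[b]$, and write $\own(i)=(q_i,j_i)$. Let $\deg(i)$ be the number of merged scopes containing $i$. Let $H$ be a $b\times b$ Hadamard matrix and $K$ a large integer constant. We build one game for each $\xi$ in a $4$-wise independent family of $\mathrm{poly}(b)$ vectors in $\{\pm1\}^b$.

The left prover receives $(s,r)\in[T]\times[b]$. It answers with $\alpha\in[-K,K]^t$, whose entries are multiples of $1/K$. The right prover receives a gate $g\in[h]$ and answers with $a^g\in A_g$. (Formally, its answers are the strings in $\{\pm1\}^{2t}$, mapped onto $A_g$ in a fixed way.) The score is
\[
\sum_{i\in I_g:\ \col(i)=s}\frac{\alpha_{q_i}H_{r,j_i}\,\xi_{j_i}\,a^g_i}{\deg(i)}\;-\;\frac1{2t\sqrt b}\sum_{q=1}^t\alpha_q^2 .
\]
The first sum has at most one term, so the score lies in $[-K^2,K^2]$. The verifier returns $1/2+\mathrm{score}/(2K^2)$. The game has size at most $M^22^{O(t)}$.

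\subsection{Completeness and soundness}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Fix strategies for the provers. Let $z_i$ be the average of $a_i^g$ over the gates containing $i$. Place $z_i$ at position $(\col(i),q_i,j_i)$ of a vector $z$ indexed by $[T]\times[t]\times[b]$, with zeros elsewhere. Put
\[
y_{s,q,r}=b^{-1/2}\sum_jH_{r,j}\,\xi_j\,z_{s,q,j},
\]
so that $\|y\|_2=\|z\|_2$. Let $\alpha_{s,q,r}$ be entry $q$ of the answer to $(s,r)$. Since $h=tb$, the expected score is exactly
\begin{equation}\label{eq:score}
\frac1{2\sqrt b\,Th}\sum_{s,q,r}\big(2\alpha_{s,q,r}y_{s,q,r}-\alpha_{s,q,r}^2\big)=\frac{\|z\|_2^2-\|y-\alpha\|_2^2}{2\sqrt b\,Th}.
\end{equation}

Suppose the system is $\delta$-inconsistent. A disputed coordinate has $z_i^2\le1-2/\Delta$. So for every $\xi$, the numerator in \eqref{eq:score} is at most $M-2\delta M/\Delta$.

Suppose the system is satisfiable. Let the right prover follow a satisfying assignment, so that $\|z\|_2^2=M$. Let the left prover round each entry of $y$ to the nearest allowed value. Entrywise, $(y-\alpha)^2\le(1+y^4)/K^2$, and $\E_\xi y^4\le3$ by $4$-wise independence. So for some $\xi$, the numerator is at least $M-4Th/K^2$. For large $K$ this is at least $M-\delta M/\Delta$.

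The largest value among our games therefore differs between the two cases by $\Omega(b^{-1/2})=\Omega(t/\sqrt M)$. Estimates to within $\ep\le c_1t/\sqrt M$ distinguish the cases, for a small constant $c_1$. Take $t=\max\{w,\lceil\ep\sqrt M/c_1\rceil\}$. As in Proposition~\ref{prop:game}, for small $c$ we have $t\le\sqrt M$, and each game has size at most $c^2L^4\ep^{-4}2^{L/2+O(1)}\le N$.
\end{proof}

\subsection{Proof of the free-game reduction}

\begin{proof}[Proof of Theorem~\ref{thm:fg}(a) and (b)]
For (a), let $V$ be the set of zero-padded lists of wire values of accepting computations. As before, $V=\{z:\nu(z)=0\}$ for a pair $\nu$ of shallow maps. Form a constraint system on an array $X$ and on the arrays of the evaluation programs for $\nu$. It has three kinds of gates:
\begin{itemize}
\item each axis-parallel plane of $X$ lies in $C\otimes C$;
\item each gate of the programs writes the correct output;
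\item each plane of the final arrays agrees with $E(0)$.
\end{itemize}
If $z\in V$, the noiseless run on $X=E(z)$ satisfies all of them.

Conversely, suppose some choice of allowed assignments disputes fewer than $\delta M$ coordinates. Give each coordinate any value assigned to it. Then $\test(X)=O(\delta)$, so $X$ is within $O(\delta)$ of some $E(z)$. The arrays form an $O(\delta)$-run, so the final arrays are within $O(\delta)$ of both $E(\nu(z))$ and $E(0)$. For small $\delta$ this forces $z\in V$. Hence an unsatisfiable circuit gives a $\delta$-inconsistent system. Choose $D$ as in Theorem~\ref{thm:ne}(a) and apply Proposition~\ref{prop:free}.

For (b), use one gate per clause. If fewer than $\delta M$ variables are disputed, some assignment violates fewer than $\Delta\delta M$ clauses. There are at least $M/3$ clauses. So Proposition~\ref{prop:free} applies with $\delta=\delta_*/(3\Delta)$ and $w=3$.
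\end{proof}

\section{Matching algorithms and running-time consequences}

\begin{proof}[Proof of Theorem~\ref{thm:ne}(c)]
Let $A$ be the payoff matrix of $\Lp$, and let $q$ be a mixed strategy of $\Rp$. Let $\hat q$ be the empirical distribution of $k=\lceil2\ep^{-2}\ln(2+\ep^2N)\rceil$ samples from $q$. Round each entry of $A(q-\hat q)/\ep$ to the nearest integer, obtaining a vector $r$. For $j\ge1$, Hoeffding's inequality gives $\Pr(|r_i|\ge j)\le2(2+\ep^2N)^{-j}$. Hence $\E\|r\|_1\le2/\ep^2$.

So every $Aq$ is within $\ep/2$, in the maximum norm, of a vector $A\hat q+\ep r$ in which $\hat q$ comes from a multiset of $k$ actions and $r$ is an integer vector with $\|r\|_1\le k':=\lfloor2/\ep^2\rfloor$. The number of such vectors is at most
\[
\binom{N+k}k\binom{2N+k'}{k'}=2^{O(\mNE)}.
\]
List them, and do the same for the other player. For each pair from the two lists, use linear programming to look for strategies such that:
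\begin{itemize}
\item each player's vector of expected payoffs is within $\ep/2$ of the listed vector;
\item each player uses only actions whose listed payoff is within $\ep$ of the largest listed payoff.
\end{itemize}
An exact equilibrium is feasible for some pair, and every feasible point is a $2\ep$-Nash equilibrium. Finally, replace $\ep$ by $\ep/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}(c)]
If $|X|\log|A|\le\ep^{-2}$ or $|Y|\log|B|\le\ep^{-2}$, enumerate the strategies of one prover and let the other respond optimally. Otherwise $\ep^2|X||A|\ge|A|/\log|A|\ge\sqrt{|A|}/2$, and likewise $\ep^2|Y||B|\ge\sqrt{|B|}/2$. The product of these two quantities is at most $\ep^4N$. So $\log(\ep^2|X||A|)$ and $\log|B|$ are both $O(\log(\ep^4N))$.

Let $k=\Theta(\ep^{-2}\log|B|)$ with a large constant. There are $\binom{|X||A|+k-1}{k}=2^{O(\mFG)}$ multisets of $k$ pairs from $X\times A$. For each one, let the right prover respond optimally to the multiset, and let the left prover respond optimally to that strategy. Output the largest value found.

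Suppose the pairs are sampled from an optimal left strategy. For each $y$, the expected maximum over $B$ of the sampling error is $O(\sqrt{\log|B|/k})\le\ep/2$. So some multiset loses at most $\ep$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
In the stated ranges $m=\Omega(\log^2N)$, and $m$ grows by at most a constant factor when $N$ increases by one. Given $n$, take the least sufficiently large $N$ for which the theorem accepts instances of size $n$. Then $m=O(n)$, which proves (i).

For (ii), put $m=\mFG$. We have $\log^2N/\ep^2=O(m\log^2m)$ and $(\log N)/\ep^2\ge\sqrt m$. So the logarithm of the stated running time is $O(m^{1-c'/2}\log^2m)$. Combine part (i), Theorem~\ref{thm:fg}(b), and the reduction of \cite{Din07}. This solves \textsc{3SAT} in time $2^{O(n^{1-\eta})}$ for some $\eta>0$.
\end{proof}

\appendix

\section{Related work}

\paragraph{Fine-grained lower bounds.} Birthday repetition was introduced in \cite{AIM14} and brought to the equilibrium search problem in \cite{BPR16}. Our term $\cY$ is a version of the Alth\"ofer gadget used there. Unequal blocks, and the idea of representing a scaled cube by few sign vectors, are due to Golowich \cite{Gol26}, on whose reductions Propositions~\ref{prop:game} and~\ref{prop:free} build. The hypothesis of Corollary~\ref{cor:time}(ii) also suffices for his proof; the new feature of that corollary is the range of $\ep$.

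\paragraph{Paths and fixed points.} Surrounding a path by forward, backward and default displacements goes back to Hirsch, Papadimitriou, and Vavasis \cite{HPV89}. Rubinstein \cite{Rub16} combined this with error-correcting codes and a local form of \EoL{}. A schedule that fills and erases two transcripts also appears in \cite{Ope26a}. The formula for $\theta_i$ is McShane's formula for extending a Lipschitz function.

\paragraph{Codes and short proofs.} Alternating computation and decoding along the axes of a product code is Spielman's approach to fault tolerance \cite{Spi96}. Ben-Sasson, Kaplan, Kopparty, Meir, and Stichtenoth \cite{BKKMS16} used tensored algebraic-geometry codes and constant-depth routing to give nonuniform linear-length PCPs with $n^\gamma$ queries. The constraint system in Theorem~\ref{thm:fg}(a) is a uniform, robust PCP of that kind. Rubinstein \cite{Rub18} used such codes to remove logarithmic factors from other fine-grained reductions. Gay and Granha Jeronimo \cite{GJ26} recently gave constant-query PCPs of length $O(n\log n)$, which can replace \cite{Din07} as the input to Theorem~\ref{thm:fg}(b). Lemma~\ref{lem:cube} uses a Kashin-type embedding of $\ell_2$ in $\ell_1$, tensored as in \cite{IS10}.

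\paragraph{Algorithms.} The two algorithms refine known ones. The size of our cover is an entropy estimate of the kind proved by Carl \cite{Car85}, and the passage from covers to equilibria follows \cite{ALSV13}. The free-game algorithm is the sampling algorithm of \cite{AIM14} with a more careful count.

\section{Proofs of the technical lemmas}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
Let $b_0=b^{1/4}$. For a unit vector $z\in\mathbb R^{b_0}$ and a random sign vector $G_r$, the variable $|\langle G_r,z\rangle|$ is subgaussian with an absolute constant. Its mean is in $[3^{-1/2},1]$, by Khintchine's inequality. Fix a $0.1$-net of the sphere of size $2^{O(b_0)}$. By a union bound, some sign matrix $G$ with $O(b_0)$ rows has $\E_r|\langle G_r,z\rangle|\in[0.55,1.05]$ at every point of the net. This average is a seminorm in $z$. So it is at most $1.05/0.9$ on the whole sphere, and hence at least $1/3$ there. Exhaustive search finds $G$ in time $2^{O(b_0^2)}$.

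If matrices $G,G'$ satisfy such lower bounds with constants $\alpha,\alpha'$, then for a matrix $Z$ with columns $Z_j$,
\[
\E_{r,r'}|G_r^\top ZG'_{r'}|\ge\alpha'\,\E_r\|Z^\top G_r\|_2\ge\alpha'\big\|(\E_r|\langle G_r,Z_j\rangle|)_j\big\|_2\ge\alpha\alpha'\|Z\|_F .
\]
Thus $\widetilde G=G^{\otimes4}$ has $O(b)$ rows, $b$ columns, and constant $1/81$. Let $\cV$ consist of the vectors $(\pm\widetilde G_r,\dots,\pm\widetilde G_r)$, with $t$ independent signs. For $z=(z_1,\dots,z_t)\in\mathbb R^h$,
\[
\max_{v\in\cV}\langle v,z\rangle\ge\E_r\sum_q|\langle\widetilde G_r,z_q\rangle|\ge\frac1{81}\sum_q\|z_q\|_2\ge\rho\|z\|_1 .
\]
The containment follows by comparing support functions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
Group the gates greedily so that every group has total scope size at most $2t$, and all but one have total scope size at least $t$. There are at most $\Delta M/t+1$ groups. Let $b$ be the least power of $16$ for which $tb$ is at least $\Delta M/t+1$, and add empty gates. Each coordinate shares a scope with fewer than $2\Delta t$ others, so greedy coloring gives $\col$. Let $\own(i)$ be any merged gate containing $i$. Coordinates with the same owner have different colors, so the map is injective.
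\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:robust}]
Every plane of a tensor codeword is a codeword, so $\test(X)\le\min_z\|X-E(z)\|$. Let $X^\circ$ be $X$ rounded to signs. Then $\|X-X^\circ\|\le\test(X)$ and $\test(X^\circ)\le2\,\test(X)$. Applying Fact~\ref{fact:test} to $X^\circ$ gives the other inequality.

\emph{(i)} Compute the function at each point, and then average along each direction in turn. Every gate is $O(1)$-Lipschitz, so the errors add up to $O(\delta)$. For $\test(X)$, use one step for each class of planes to write each plane's distance from $C\otimes C$ on that plane. This distance is also Lipschitz. Then average.

In the other two parts, gates work line by line. To \emph{decode} a line, round it to signs and take the nearest word of $C'$. There is a constant $c_2>0$ such that every view within $c_2$ of a word of $C'$ is decoded to that word.

\emph{(ii)} Decode the lines in directions $1,\dots,D$ in turn. Let $e_i(p)\in[0,2]$ be the distance from $E(z)$ at the point $p$ after $i$ steps. Let $Q_i(p)$ be the subcube obtained by varying the first $i$ coordinates of $p$. Put $\beta_0=e_0$. Put $\beta_i(p)=2$ if the mean of $\beta_{i-1}$ on $Q_i(p)$ is at least $c_2/2$, and $\beta_i(p)=0$ otherwise.

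By Markov's inequality, the mean of $\beta_D$ is at most $(4/c_2)^D\eta_0$. Since $\beta_D$ is constant, it vanishes when $\eta_0$ is small. It remains to show, by induction on $i$, that $(e_i-\beta_i)_+$ has mean $O(\delta)$.

Lines in direction $i$ on which $\beta_i=2$ contribute nothing. Take a line on which $\beta_i=0$. The function $\beta_{i-1}$ is constant on each subcube $Q_{i-1}$. So its mean on the line equals its mean on $Q_i$, which is below $c_2/2$. The line can therefore be decoded wrongly only if the error of its view, plus the mean of $(e_{i-1}-\beta_{i-1})_+$ on it, exceeds $c_2/2$. By induction and Markov's inequality, the expected fraction of such lines is $O(\delta)$. Writing the output adds at most $\delta$.

\emph{(iii)} Every step will decode its input lines and apply a function to them. In the noiseless run on $E(z)$, all these lines will lie in $C'$. If the inputs of such a step are within $\zeta'$ of their noiseless values, then the expected fraction of wrongly decoded lines is $O(\zeta'+\delta)$. Its output is thus within $O(\zeta'+\delta)$ of the noiseless output. As there are $O(1)$ steps, it is enough to describe the noiseless run.

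Consider first a map $\phi$ that acts on the lines in one direction, say the first, by polynomial maps of degree at most $d$. Each coefficient is a function of the index $\lambda\in[k]^{D-1}$ of the line. Extend it to a word of $C^{\otimes(D-1)}$. On line $\lambda\in[\ell]^{D-1}$ of $E(z)$, apply the polynomial map with these extended coefficients to the first $k$ symbols, and encode the $k$ results by $C$.

As a function of $\lambda$, each result is a sum of products of at most $d+1$ words of $C^{\otimes(D-1)}$. So the new array lies in $C\otimes C'^{\otimes(D-1)}$, and its restriction to $[k]^D$ is $\phi(z)$. In each remaining direction in turn, replace every line by the $C$-encoding of its first $k$ symbols. The result lies in $C^{\otimes D}$ and extends $\phi(z)$, so it is $E(\phi(z))$.

Two encodings can also be added line by line. It remains to build projections from additions and from linear maps acting on lines.

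Every permutation of $[k]^D$ is a product of $2D-1$ permutations, each acting within the lines of one direction. This is Clos routing. K\"onig's edge-coloring theorem writes the permutation as one acting within lines in the first direction, then one acting within the transverse hyperplanes, then another acting within those lines; now recurse on the hyperplanes.

Setting chosen entries to zero is a linear map on lines. So it is enough to treat $y=z\circ\pi$ for an arbitrary map $\pi$ of positions. Order the positions lexicographically. After permuting the output, we may assume that $\pi$ is nondecreasing. Put $y_0=0$. The difference $y_j-y_{j-1}$ vanishes unless $j=1$ or $\pi(j)\ne\pi(j-1)$. On these positions the maps $j\mapsto\pi(j)$ and, for $j>1$, $j\mapsto\pi(j-1)$ are injective. So the vector of differences is a difference of two permuted copies of $z$ with some entries set to zero. We recover $y$ from it by the prefix-sum matrix
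\[
I^{\otimes D}+\sum_{i=1}^DI^{\otimes(i-1)}\otimes U\otimes J^{\otimes(D-i)},
\]
where $J$ is the all-ones $k\times k$ matrix and $U$ is its strictly lower triangular part. Each term is a product of $D$ linear maps acting on lines.
\end{proof}

\begin{thebibliography}{SAKSD01}\small
\bibitem[AIM14]{AIM14} S. Aaronson, R. Impagliazzo, D. Moshkovitz. AM with multiple Merlins. CCC 2014.
\bibitem[ALSV13]{ALSV13} N. Alon, T. Lee, A. Shraibman, S. Vempala. The approximate rank of a matrix and its algorithmic applications. STOC 2013.
\bibitem[BKKMS16]{BKKMS16} E. Ben-Sasson, Y. Kaplan, S. Kopparty, O. Meir, H. Stichtenoth. Constant rate PCPs for Circuit-SAT with sublinear query complexity. J. ACM 63(4), 2016.
\bibitem[BPR16]{BPR16} Y. Babichenko, C. Papadimitriou, A. Rubinstein. Can almost everybody be almost happy? ITCS 2016.
\bibitem[Car85]{Car85} B. Carl. Inequalities of Bernstein--Jackson-type and the degree of compactness of operators in Banach spaces. Ann. Inst. Fourier 35, 1985.
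\bibitem[Din07]{Din07} I. Dinur. The PCP theorem by gap amplification. J. ACM 54(3), 2007.
\bibitem[GJ26]{GJ26} W. Gay, F. Granha Jeronimo. Constant-query PCPs of length $O(n\log n)$ for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.
\bibitem[Gol26]{Gol26} N. Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. arXiv:2609.07136.
\bibitem[GS96]{GS96} A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. J. Number Theory 61, 1996.
\bibitem[HPV89]{HPV89} M. Hirsch, C. Papadimitriou, S. Vavasis. Exponential lower bounds for finding Brouwer fixed points. J. Complexity 5, 1989.
\bibitem[IS10]{IS10} P. Indyk, S. Szarek. Almost-Euclidean subspaces of $\ell_1^N$ via tensor products. RANDOM 2010.
\bibitem[LMM03]{LMM03} R. Lipton, E. Markakis, A. Mehta. Playing large games using simple strategies. EC 2003.
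\bibitem[MIT26]{MIT26} MIT Hardness Group et al. ETH is dead, long live SH. arXiv:2611.02650.
\bibitem[Ope26a]{Ope26a} OpenAI. The PCP-for-PPAD conjecture: a quasilinear reduction. Preprint, github.com/openai/math, September 2026.
\bibitem[Ope26b]{Ope26b} OpenAI. The Exponential Time Hypothesis is false. Preprint, github.com/openai/math, October 2026.
\bibitem[Rub16]{Rub16} A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. FOCS 2016.
\bibitem[Rub18]{Rub18} A. Rubinstein. Hardness of approximate nearest neighbor search. STOC 2018.
\bibitem[SAKSD01]{SAKSD01} K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. IEEE Trans. Inform. Theory 47, 2001.
\bibitem[Spi96]{Spi96} D. Spielman. Highly fault-tolerant parallel computation. FOCS 1996.
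\bibitem[Vid15]{Vid15} M. Viderman. A combination of testability and decodability by tensor products. Random Structures Algorithms 46, 2015. arXiv:1105.5806.
\end{thebibliography}

\end{document}
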